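# Wilks' theorem for empirical likelihood up to the feasibility boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the empirical likelihood ratio for $r\to\infty$ moment restrictions and $n$ observations whenever $\limsup r/n<1/2$. Above $1/2$ the statistic is infinite with high probability for continuous data. The limit is normal. Its centering and variance are explicit functions of $r$ and $n$, and they are the same for all distributions whose quadratic forms concentrate. Consequently, chi-square calibration is valid if and only if $r=o(n^{2/3})$. We prove sufficiency of this rate for every generalized empirical likelihood under a sixth-moment condition. For geometrically $\beta$-mixing time series, a blockwise version allows $r$ of order $n/\log^2n$.

## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. centered vectors in $\mathbb R^r$ with nonsingular covariance. In applications $X_i=\psi(D_i,\theta_0)$ is a moment function evaluated at the true parameter. The empirical likelihood (EL) ratio statistic is
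$$W=-2\log\sup\Big\{\prod_i n\pi_i:\ \pi_i\ge0,\ \sum_i\pi_i=1,\ \sum_i\pi_iX_i=0\Big\}=2\sup_\lambda\sum_i\log(1+\lambda'X_i).$$
It is invariant under invertible linear maps, so we take $EX_iX_i'=I$. Both $r$ and the law of $X_i$ may depend on $n$. Put $\kappa=r/n$.

For fixed $r$, $W\Rightarrow\chi^2_r$ (Owen, 1990). We ask how large $r$ can be while $W$ remains asymptotically distribution-free.

### Previous results

The limit $(W-r)/\sqrt{2r}\Rightarrow N(0,1)$ was previously known in the following ranges.

- Hjort, McKeague and Van Keilegom (2009) reached $r=o(n^{1/3})$.
- Chen, Peng and Qin (2009) obtained rates up to $r=o(n^{1/2})$ in a linear factor model. They argued that this is likely the best rate for EL, and obtained $o(n^{2/3})$ for its least-squares simplification. See also the account in He et al. (2020).
- For dependent data, Chang, Chen and Chen (2015) reached $r=o(n^{2/15})$ for blockwise generalized EL.

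Larger dimensions have been handled by changing the statistic. One can add penalties (Lahiri and Mukhopadhyay, 2012; Chang, Tang and Wu, 2018; Chang et al., 2025) or pseudo-observations (Chen, Pan, Yang and Zhou, 2015).

There is a geometric barrier at $\kappa=1/2$ (Tsao, 2004). For every absolutely continuous law, $P(W<\infty)\le P\{\mathrm{Bin}(n-1,\frac12)\ge r\}$ by Wagner and Welzl (2001). To my knowledge, no limit law for $W$ was known between $r\asymp n^{1/2}$ and this barrier.

### New results

Write $\|\cdot\|_q$ for the $L^q$ norm. Write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. We use two conditions.

**(M)** $\sup_{|u|=1}E|u'X_1|^6\le K$, with $K$ independent of $n$.

**(Q)** For each $q\ge2$ there is $K_q(n)=n^{o(1)}$ such that $\|X_1'BX_1-\operatorname{tr}B\|_q\le K_q(n)\|B\|_F$ for all matrices $B$.

Conditions like (Q) are standard in random matrix theory (Bai and Zhou, 2008; Ma and Misiakiewicz, 2026). They require neither symmetry nor independent coordinates. Examples are given in Section 7.

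Let $g\sim N(0,1)$. For $\sigma,\tau>0$ put
$$\omega=\omega_{\sigma,\tau}(g)=\frac{2}{1+\sigma g+\sqrt{(1+\sigma g)^2+4\tau}}.$$
For $0<\kappa<1/2$, Lemma 5 shows that the system
$$E\omega=1,\qquad E\frac{\tau\omega^2}{1+\tau\omega^2}=\kappa\tag{1}$$
has a unique solution $(\sigma_\kappa,\tau_\kappa)$. At this solution define
$$s_\kappa=E\omega^2,\qquad \Psi(\kappa)=-2E\log\omega,\qquad v(\kappa)=\operatorname{Var}(2\log\omega+\tau_\kappa\omega^2)-2\sigma_\kappa^2s_\kappa .$$

**Theorem 1.** *Assume (M), (Q), $r\to\infty$ and $\limsup r/n<1/2$. Then*
$$\frac{W-n\Psi(r/n)}{\sqrt{n\,v(r/n)}}\Rightarrow N(0,1).$$

So $W$ stays asymptotically pivotal up to the barrier. In the lower part of the range, (Q) is not needed.

**Theorem 2.** *Let $\rho$ be concave, and $C^4$ near $0$, with $\rho(0)=0$, $\rho'(0)=1$ and $\rho''(0)=-1$. Let $W_\rho=2\sup_\lambda\sum_i\rho(\lambda'X_i)$ be the generalized EL ratio. Assume only (M), $r\to\infty$ and $r=o(n^{2/3})$. Then $(W_\rho-r)/\sqrt{2r}\Rightarrow N(0,1)$.*

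**Corollary 3 (sharp thresholds).** *Under the assumptions of Theorem 1:*

1. *$(W-r)/\sqrt{2r}\Rightarrow N(0,1)$ if and only if $r=o(n^{2/3})$. If $r/n^{2/3}\to\infty$, the size of the $\chi^2_r$ test tends to one.*
2. *The Bartlett-type correction $(W-r-r^2/2n)/\sqrt{2r}$ tends to $N(0,1)$ if and only if $r=o(n^{4/5})$.*

Thus $n^{1/2}$ is not the limit for EL. The exponent $2/3$ matches the one for parametric likelihoods in Portnoy (1988) and Chardon, Pathak and Zhivotovskiy (2026).

**Corollary 4 (dependent data).** *Let $(X_t)$ be centered and strictly stationary, with $\beta$-mixing coefficients $\beta_n(k)$. Form $J=\lfloor n/(m+b)\rfloor$ sums over blocks of length $m$, separated by gaps of length $b$. Suppose $J\to\infty$ and $J\beta_n(b)\to0$. Then Theorems 1 and 2 and Corollary 3 hold for the ratio computed from the block sums. Here $n$ is replaced by $J$, and the hypotheses apply to the standardized block sum.*

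For example, suppose $\beta_n(k)\le n^Ce^{-ck}$. Take $b=\lceil\log^{3/2}n\rceil$ and $m=\lceil\log^2n\rceil$, which discards a vanishing fraction of the data. Theorem 1 then allows $r\le(\frac12-\eta)n/\log^2n$ for any $\eta>0$. Theorem 2 allows $r=o(n^{2/3}/\log^{4/3}n)$.

**Scope.** Inverting these tests gives confidence sets for $\theta_0$ in any dimension, without identification assumptions. Since $\inf_\theta W(\theta)\le W(\theta_0)$, they also give valid, possibly conservative, overidentification tests. We do not study the law of the EL estimator. Our assumptions are not nested with those of Hjort et al. or of Chang, Chen and Chen. Condition (M) concerns all directions rather than coordinates, and Corollary 4 uses gaps and $\beta$-mixing rather than $\alpha$-mixing.

### Method

We use leave-one-out expansions as in El Karoui (2018) and Sur, Chen and Candès (2019). We also use Gordon's (1985) comparison in the manner of Thrampoulidis, Oymak and Hassibi (2015).

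Universality theorems such as that of Montanari and Saeed (2022) compare optimal values up to $o(n)$, whereas we need $o(\sqrt r)$. Zhang et al. (2026) prove, under a Poincaré inequality, a Gaussian approximation for a fresh score that is related to (14) below. Even an error of $n^{-1/2}$ in such an approximation is too large for us when $r\asymp n$.

Our main step uses the first-order condition as a Stein identity twice. The second use multiplies two errors of order $n^{-1/2}$ and gives an error of essentially $1/n$ per observation.

## 2. The scalar system

Put $Y=1+\sigma g$, $R=\sqrt{Y^2+4\tau}$ and $\ell(y)=y-1-\log y$. Then
$$\omega=\frac{R-Y}{2\tau},\qquad \frac1\omega=1+\sigma g+\tau\omega,\qquad \partial_g\omega=-\frac{\sigma\omega^2}{1+\tau\omega^2}.\tag{2}$$
In particular, $y=\omega$ is the unique minimizer of $(\sigma g+\tau\omega)y+\ell(y)$.

If $\tau\to0$ and $\sigma^2\lesssim\tau$, then in every $L^q$,
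$$\omega=1-\sigma g+O(\tau),\qquad\log\omega=-\sigma g+O(\tau).\tag{3}$$
On $\{Y\ge1/2\}$ this is Taylor's formula. The complement has probability at most $e^{-c/\tau}$, and $\omega^{\pm1}\le C(1+|g|)/\tau$.

**Lemma 5.**

(a) *System (1) has a unique solution, continuous in $\kappa$. Given its second equation, the first is equivalent to $\tau^2E\omega^2=\kappa\sigma^2$. At the solution, $E[g\omega]=-\sqrt{\kappa s_\kappa}$.*

(b) *For $\kappa$ bounded away from $1/2$, $\sigma_\kappa^2\asymp\tau_\kappa\asymp v(\kappa)\asymp\kappa$. As $\kappa\to0$, $\sigma_\kappa^2\sim\tau_\kappa\sim\kappa$, $s_\kappa\to1$ and $v\sim2\kappa$.*

(c) *$\Psi(\kappa)\ge-\log(1-\kappa)$, and $\Psi(\kappa)=\kappa+\kappa^2/2+(5/3+o(1))\kappa^3$ as $\kappa\to0$.*

*Proof.* (a) Given the second equation, Gaussian integration by parts gives $E[g\omega]=-\sigma\kappa/\tau$. Multiplying the middle identity in (2) by $\omega$ then gives $1-E\omega=\tau E\omega^2-\sigma^2\kappa/\tau$. This proves the stated identities.

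The first equation says $ER=1+2\tau$. For fixed $\sigma>0$, the function $ER-1-2\tau$ is concave in $\tau$, positive at $0$, and tends to $-\infty$. So it has one root $\tau(\sigma)$, which is continuous in $\sigma$. Since $(ER)^2\le1+\sigma^2+4\tau$, we have $\tau(\sigma)\le\sigma/2$.

The second equation says $\kappa=(1-E[Y/R])/2$. Along $\tau(\sigma)$ the right side lies in $(0,1/2)$. It tends to $0$ as $\sigma\to0$ and to $1/2$ as $\sigma\to\infty$. This proves existence.

Let $\omega$ and $\tilde\omega$ be solutions for $\kappa$ and $\tilde\kappa$. We have $E[(\sigma g+\tau\omega)\omega]=0$. The minimizing property and Cauchy–Schwarz give
$$E\ell(\tilde\omega)-E\ell(\omega)\ge-E[(\sigma g+\tau\omega)\tilde\omega]\ge\sigma\|\tilde\omega\|_2(\sqrt{\tilde\kappa}-\sqrt\kappa),\tag{4}$$
strictly unless $\tilde\omega=\omega$. If $\tilde\kappa=\kappa$, exchanging the two solutions forces $\tilde\omega=\omega$, and (2) then determines $(\sigma,\tau)$. Hence $\sigma\mapsto\kappa$ is a continuous bijection between intervals, so its inverse is continuous.

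(b) Drop the subscripts and let $t=\sigma g+\tau\omega$. Then $E[gt]=\sigma(1-\kappa)$, $Et^2=\sigma^2(1-\kappa)$ and $E[t^2/(1+t)]=\tau$. Cauchy–Schwarz gives $\sigma^2/4\le\tau E[g^2(1+t)]$, so $\sigma^2\lesssim\tau$ for bounded $\sigma$. The limits as $\kappa\to0$ now follow from (1), (3) and (a). By continuity, it remains to show $v>0$.

Let $a_k$ be the orthonormal Hermite coefficients of $\omega$, and put $p(u)=\sum_ka_k^2u^k$. The function $e=-\log\omega-\tau\omega^2/2$ satisfies $\partial_ge=\sigma\omega$. Hence $\operatorname{Var}e=\sigma^2\int_0^1p$. On $[0,1]$, $p$ is increasing and convex, with $p(0)=1$, $p(1)=s$ and
$$p'(1)=E(\partial_g\omega)^2\le\sigma^2\kappa/\tau^2=s.$$
So $p(u)\ge\max(1,su)$. Integrating gives $v=4\operatorname{Var}e-2\sigma^2s\ge2\sigma^2/s$.

(c) We have $\Psi=2E\ell(\omega)$ and $\Psi(0+)=0$. Using (4) in both directions gives $\Psi'=Eu/\kappa$, where $u=\tau\omega^2$. Since $\kappa=E[u/(1+u)]$, Jensen's inequality gives $\Psi'\ge1/(1-\kappa)$.

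By (3), $\operatorname{Var}u\sim4\kappa^3$. Expanding around $Eu$ gives $\kappa=Eu/(1+Eu)-(4+o(1))\kappa^3$. Therefore $\Psi'=1+\kappa+(5+o(1))\kappa^2$. ∎

## 3. Proof of Theorem 2

We use the following bound of Oliveira (2016). For $N$ i.i.d. isotropic vectors in $\mathbb R^k$ satisfying (M), with probability at least $1-2e^{-y}$,
$$\lambda_{\min}\Big(N^{-1}\sum_jX_jX_j'\Big)\ge1-C_K\sqrt{(k+y)/N}.\tag{5}$$
Also, (M) implies that $|X_1|$, $X_1'X_2$ and $n^{-1/2}|\sum_jX_j|$ are $O(\sqrt r)$ in $L^6$.

**Reduction to two sums.** Let $S=n^{-1}\sum X_iX_i'$ and $Z=n^{-1/2}\sum X_i$. By (5), with probability tending to one, $\sum_{j\ne i}X_jX_j'\succeq nI/2$ for every $i$. Call this event $\mathcal E$.

On $\mathcal E$, let $u_i=n^{-1/2}X_i'S^{-1}Z$ be the fitted values from regressing $1$ on $X_i$. Then
$$\sum_i(1-u_i)X_i=0,\qquad\sum_iu_i=\sum_iu_i^2=Z'S^{-1}Z.$$
The deletion formula is $u_i=h_i+(1-h_i)X_i'\beta_i$. Here the leverage satisfies $h_i\le\min(1,2|X_i|^2/n)$. The coefficient $\beta_i$ is fitted without row $i$, and $|\beta_i|\le2|\sum_{j\ne i}X_j|/n$ on $\mathcal E$.

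Using $h_i\le\sqrt{h_i}$ and independence, we get $\|u_i1_{\mathcal E}\|_6\lesssim\sqrt\kappa$. Therefore $\sum u_i^4=O_p(r^2/n)$ and $\max u_i^6=O_p(r^3/n^2)=o_p(1)$.

Let $\rho^*(u)=\sup_t\{\rho(t)-(1-u)t\}$. Near zero it equals $u^2/2+\rho'''(0)u^3/6+O(u^4)$. Since $\sum(1-u_i)X_i=0$,
$$2\sum\rho(u_i)\le W_\rho\le2\sum\rho^*(u_i).$$
Expanding both sides gives
$$W_\rho=Z'S^{-1}Z+\tfrac13\rho'''(0)\sum u_i^3+O_p(r^2/n).$$
By hypothesis, $r^2/n=o(\sqrt r)$.

**The quadratic term.** Put $T_i=X_iX_i'-I$. Then $E|T_1X_2|^2\lesssim r^2$, $E|T_1X_1|^2\lesssim r^3$ and $|ET_1X_1|\lesssim r$. Splitting $(S-I)Z=n^{-3/2}\sum_{i,j}T_iX_j$ into diagonal and off-diagonal parts gives $E|(S-I)Z|^2\lesssim r^2/n$. Since $S^{-1}=I-(S-I)+(S-I)S^{-1}(S-I)$,
$$Z'S^{-1}Z=|Z|^2-n^{-2}\sum_{i,j,k}X_j'T_iX_k+O_p(r^2/n).$$
The terms with $i=j=k$ contribute $O_p(r^2/n)$. Each other index pattern contributes $O(r/\sqrt n)$ in $L^2$:

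- For distinct indices, the kernel is completely degenerate.
- For $j=k\ne i$, the sum over $i$ has independent centered terms given $X_j$.
- For $i=j\ne k$ or $i=k\ne j$, split $T_iX_i$ into its mean and its centered part.

Moreover, $n^{-1}\sum|X_i|^2=r+O_p(r/\sqrt n)$. So
$$Z'S^{-1}Z=r+n^{-1}\sum_{i\ne j}X_i'X_j+o_p(\sqrt r).$$
Hall's (1984) central limit theorem for a degenerate kernel $H$ requires $(EG^2+EH^4/n)/(EH^2)^2\to0$, where $G(x,y)=E[H(X_1,x)H(X_1,y)]$. Here $G=H=x'y$, $EH^2=r$ and $EH^4\lesssim r^2$. Thus $(Z'S^{-1}Z-r)/\sqrt{2r}\Rightarrow N(0,1)$.

**The cubic term.** Let $y_i=n^{-1}\sum_{j\ne i}X_i'X_j$, so that $\|y_i\|_6\lesssim\sqrt\kappa$. We have
$$u_i-y_i=n^{-1/2}X_i'(S^{-1}-I)Z+|X_i|^2/n.$$
Hence $\sum(u_i-y_i)^2=O_p(r^2/n)$. By Cauchy–Schwarz, $\sum u_i^3=V+O_p(r^2/n)$, where $V=\sum y_i^3$. Also $EV=n^{-2}(n-1)E(X_1'X_2)^3=o(1)$.

Delete row $k$, and write $a_i=X_i'X_k/n$ and $\tilde y_i=y_i-a_i$. The deletion changes $V$ by
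$$y_k^3+\sum_{i\ne k}(3\tilde y_i^2a_i+3\tilde y_ia_i^2+a_i^3).$$
Apart from $\sum\tilde y_i^2a_i$, this is $O(\kappa^{3/2})$ in $L^2$ by Hölder's inequality. For the remaining term,
$$E\Big(\sum_{i\ne k}\tilde y_i^2a_i\Big)^2=n^{-2}\sum_{i,j\ne k}E[\tilde y_i^2\tilde y_j^2X_i'X_j]\lesssim\kappa^2\sqrt r.$$
The Efron–Stein inequality gives $\operatorname{Var}V\lesssim n\kappa^2\sqrt r=o(r)$. So $\sum u_i^3=o_p(\sqrt r)$. ∎

Theorem 2 and Lemma 5 prove Theorem 1 when $r\le n^{0.6}$. Passing to subsequences, we assume in Sections 4–6 that
$$r\ge n^{0.6},\qquad \kappa\to\kappa_0\in[0,1/2).$$

## 4. Universality at the scale of the fluctuations

### 4.1 A regularized problem

Let $\mathcal P$ be the class of centered isotropic laws satisfying (M) and (Q). Enlarge the constants so that $\mathcal P$ contains $\gamma=N(0,I)$. This class is closed under mixtures.

Let $L=n^\varepsilon$ for a small $\varepsilon>0$. Choose a smooth nondecreasing $k:\mathbb R\to[1/(2L),2L]$ with $k(y)=y$ on $[1/L,L]$, such that each derivative is bounded by a power of $L$. From now on, define $\rho$ by
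$$\rho(0)=0,\qquad\rho'(0)=1,\qquad\rho''(t)=-k(1+t)^{-2}.$$
Thus $\rho(t)=\log(1+t)$ when $1+t\in[1/L,L]$.

Take a sample of $N=n+O(1)$ i.i.d. rows with law $\nu\in\mathcal P$. Let $\Phi$ and $\lambda$ be the maximum and the maximizer of
$$F(\lambda)=\sum_j\rho(X_j'\lambda)-|\lambda|^2/2.$$
Put
$$t_j=X_j'\lambda,\quad w_j=\rho'(t_j),\quad d_j=-\rho''(t_j),\quad H=I+\sum_jd_jX_jX_j',\quad A=H^{-1}.$$
The first-order condition is $\sum_jw_jX_j=\lambda$.

**Proposition 6.** *Let $N=n$ and $\mu\in\mathcal P$. If $\varepsilon$ is small enough, then for every bounded $h$ with three bounded derivatives,*
$$\sup_b\big|E_\mu h(\Phi/\sqrt r-b)-E_\gamma h(\Phi/\sqrt r-b)\big|\to0.$$

**Notation.** For a random scalar or vector $V$, write $V\prec b$ or $V=O_\prec(b)$ if $\||V|\|_q\le C_qL^Cb$ for every $q$. The exponent $C$ does not depend on $q$ or $\varepsilon$. Bounds are uniform over $\mathcal P$ and over row and coordinate indices. They are stable under products, conditional expectations and maxima over $O(n)$ indices. Only finitely many exponents occur, so we choose $\varepsilon$ to make every factor $L^C$ at most $n^{0.01}$.

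A *test function* is a deterministic smooth $\varphi$ whose derivatives of orders $j=0,1,\dots$ are bounded by $C_jL^{C_j}(1+|\xi|)^{C_j}$.

Let $x$ be a further independent row with any law in $\mathcal P$, and let $E_x$ integrate over $x$ only. If $B$ is independent of $x$ and $\|B\|_F\prec b$, then (Q) gives
$$Bx\prec b,\qquad x'Bx-\operatorname{tr}B\prec b.$$
In the first bound $B$ may be rectangular. By duality, for any random scalar $a\prec b$,
$$E_x[ax]\prec b,\qquad\|E_x[a(xx'-I)]\|_F\prec b.\tag{6}$$

**Lemma 7.** *For every $D$, with probability $1-O(n^{-D})$, the eigenvalues of $\sum_jX_jX_j'$ lie in $[cn/L,Ln]$.*

*Proof.* All events below have the stated probability. By (Q), $\max|X_j|^2\le n$. The matrix Chernoff bound for the truncated rows gives the upper bound.

Let $S_1$ be the sum of $X_jX_j'$ over the first $\lceil3N/4\rceil$ rows. For a small constant $\eta$, let $R=(S_1+\eta nI)^{-1}$, and let $R_j$ omit row $j$. By (Q), $q_j:=X_j'R_jX_j\ge\operatorname{tr}R-o(1)$. Also
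$$\sum_j\frac{q_j}{1+q_j}=\operatorname{tr}(S_1R)\le r\le n/2.$$
Hence $\operatorname{tr}R\le3$. The span $\mathcal V$ of the eigenvectors of $S_1$ with eigenvalue at most $\eta n$ therefore has dimension at most $6\eta n$.

Apply (5) conditionally on $S_1$. For small $\eta$, the remaining rows satisfy $\sum(X_j'u)^2\ge n|u|^2/8$ on $\mathcal V$.

Let a unit vector $u$ have component of length $a$ in $\mathcal V^\perp$. Then $(\sum_j(X_j'u)^2)^{1/2}$ is at least
$$\max\Big\{a\sqrt{\eta n},\ \sqrt{(1-a^2)n/8}-a\sqrt{Ln}\Big\}\ge c\sqrt{n/L}.\qquad∎$$

The ridge term gives polynomial moment bounds on the exceptional event. So the inverse of the modulus of strong concavity of $F$ is $O_\prec(1/n)$. Since $\nabla F(0)=\sum X_j\prec\sqrt{nr}$, we obtain
$$\|A\|\prec1/n,\qquad\|A\|_F\prec n^{-1/2},\qquad\lambda\prec\sqrt\kappa.$$
The data matrix has operator norm $O_\prec(\sqrt n)$.

### 4.2 Adding one row

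Add an independent row $X$ with any law in $\mathcal P$. A superscript $+$ refers to the enlarged sample. Put
$$\xi=X'\lambda,\quad\delta=\lambda^+-\lambda,\quad\Delta(X)=\Phi^+-\Phi,\quad t_0=X'\lambda^+,$$
$$w_0=\rho'(t_0),\quad d_0=-\rho''(t_0),\quad\theta=(1+d_0X'AX)^{-1}.$$

**Lemma 8.**

(a) *$t_0\prec\sqrt\kappa$, $\Delta\prec\sqrt\kappa$, and $\delta=w_0AX+\zeta$ with $\zeta\prec1/n$. Hence $B\delta\prec b/n$ whenever $B$ depends only on the original sample and $\|B\|_F\prec b$.*

(b) *$A^+X=\theta AX+O_\prec(1/n)$ and $\|A^+-A\|_F\prec1/n$.*

(c) *$\operatorname{tr}(A^+-A)\prec1/n$, and $\sum_j\{\varphi(t_j^+)-\varphi(t_j)\}\prec1$ for test functions $\varphi$.*

*Proof.* (a) Subtracting the first-order conditions gives $\tilde H\delta=w_0X$, where $\tilde H$ averages $-\nabla^2F$ between $\lambda$ and $\lambda^+$. So $t_0=\xi+a\rho'(t_0)$, with $0\le a=X'\tilde H^{-1}X\prec\kappa$.

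Since $\rho'$ decreases, $|w_0|\le|\rho'(\xi)|\prec1$. This bounds $t_0$. It also bounds $\Delta$, because $\rho(\xi)\le\Delta\le\rho(t_0)$.

By independence, $X_j'AX\prec n^{-1/2}$. Taylor's formula gives
$$\nabla F(\lambda+w_0AX)=-w_0X+\sum_jO_\prec(1/n)X_j=-w_0X+O_\prec(1).$$
On the other hand, $\nabla F(\lambda+\delta)=-w_0X$. Strong concavity gives $\zeta\prec1/n$.

(b) By (a), $X_j'\delta\prec n^{-1/2}$. So $D=\sum_j(d_j^+-d_j)X_jX_j'$ satisfies $\|D\|\prec\sqrt n$. Both claims follow from
$$A^+-A=-A^+(d_0XX'+D)A.$$

(c) Let $b_j\prec1$ depend only on the original sample. Then
$$\sum_jb_j\{\varphi(t_j^+)-\varphi(t_j)\}=\Big(\sum_jb_j\varphi'(t_j)X_j\Big)'\delta+O_\prec(1)\prec1,$$
by (a), because the vector in parentheses is $O_\prec(n)$. Taking $b_j=1$ gives the second claim. Taking $b_j=n|AX_j|^2$ and $\varphi=-\rho''$ gives $\operatorname{tr}(ADA)\prec1/n$. By (b), $\operatorname{tr}(A^+-A)=-\operatorname{tr}(ADA)+O_\prec(1/n)$. ∎

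For a test function $\varphi$, define
$$U_\varphi=E_x[x\varphi(x'\lambda)],\qquad M_\varphi=E_x[(xx'-I)\varphi(x'\lambda)].$$
By (6), $U_\varphi\prec1$ and $\|M_\varphi\|_F\prec1$. Let $\bar\lambda=E\lambda$.

**Lemma 9.** *Let $a$ be a deterministic function with $a(x)\prec1$. Each of $\operatorname{tr}A$, $n^{-1}\sum_j\varphi(t_j)$ and $E_x[a(x)\varphi(x'\lambda)]$ is within $O_\prec(n^{-1/2})$ of its mean. Moreover,*
$$U_\varphi-EU_\varphi=E[\varphi'(x'\lambda)]\,(\lambda-\bar\lambda)+O_\prec(n^{-1/2}).$$

*Proof.* Suppose deleting any row changes a scalar or vector statistic by $O_\prec(1/n)$. Burkholder's inequality for its Doob martingale, which is dimension-free in Hilbert space, puts it within $O_\prec(n^{-1/2})$ of its mean.

Lemma 8(c) gives this increment bound for the first two statistics. For the third, the increment is $E_x[a\varphi'x]'\delta+O_\prec(1/n)$, and Lemma 8(a) applies.

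Finally, let $c_\varphi=E\varphi'(x'\lambda)$. By (6), the increment of $U_\varphi-c_\varphi\lambda$ is
$$(E_x\varphi'-c_\varphi)\delta+M_{\varphi'}\delta+O_\prec(1/n).$$
This is $O_\prec(1/n)$ by the scalar case and Lemma 8(a). ∎

**Lemma 10.**

(a) *Let $a\prec1$ depend on $x$ and the original sample. Then*
$$E_x[a(x'AX)^2(x'X)]\prec n^{-1},\qquad E_x[a(x'AX)^3]\prec n^{-2}.$$

(b) *$E_x[\varphi(x'\lambda)(x'AX_j)^3]\prec n^{-2}$ for each row $X_j$ of the sample.*

(c) *If $\operatorname{tr}M_\varphi\prec1$, then $\operatorname{tr}(M_\varphi A)\prec1/n$.*

*Proof.* (a) Let $B_k=E_x[ax_k(xx'-I)]$, so that $\|B_k\|_F\prec1$. Then
$$E_x[ax(x'AX)^2]=|AX|^2E_x[ax]+(X'AB_kAX)_{k\le r}.$$
The last vector has conditional mean $E_x[ax(x'A^2x-\operatorname{tr}A^2)]$, which is $O_\prec(n^{-3/2})$ by (6). By (Q), each coordinate deviates from its mean by $O_\prec(n^{-2})$. So the whole vector is $O_\prec(n^{-3/2})$.

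Now take inner products with $X$ and with $AX$. Use $|AX|^2\prec1/n$, $X'E_x[ax]\prec1$ and $X'AE_x[ax]\prec1/n$.

(b) By Lemma 8,
$$E_x[\varphi(x'\lambda^+)(x'A^+X)^3]=\theta^3E_x[\varphi(x'\lambda)(x'AX)^3]+O_\prec(n^{-2}).$$
Apply (a), regarding $X_j$ as the added row.

(c) Write $M=M_\varphi$. By (6), $\|M^+-M\|_F\prec n^{-1/2}$, so $M^+X\prec1$. By (a) and the bound $U_{\varphi'}'AX\prec1/n$,
$$X'(M^+-M)AX=w_0E_x\big[\{(x'X)(x'AX)-X'AX\}\,\varphi'(x'\lambda)\,x'AX\big]+O_\prec(1/n)\prec1/n.$$
Lemma 8(b) and (Q) now give
$$X'M^+A^+X=\theta X'MAX+O_\prec(1/n)=\theta\operatorname{tr}(M^+A^+)+O_\prec(1/n).$$
Regard each $X_j$ in turn as the added row. We get $X_j'MAX_j=\theta_j\operatorname{tr}(MA)+O_\prec(1/n)$, where $\theta_j>0$ and $1/\theta_j\prec1$. Therefore
$$\operatorname{tr}M=\operatorname{tr}(MAH)=\Big(1+\sum_jd_j\theta_j\Big)\operatorname{tr}(MA)+O_\prec(1).$$
The reciprocal of the factor in parentheses is $O_\prec(1/n)$. ∎

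### 4.3 The increment of the maximum

Fix $N=n-1$. Until the end of Section 5, the symbols $\tau,\sigma,s,e$ without subscripts denote the following finite-sample quantities.

Let $\tau=E\operatorname{tr}A$. By Lemma 9 and (Q), $X'AX=\tau+O_\prec(n^{-1/2})$. Define test functions $t,w,e$ by
$$t(\xi)=\xi+\tau w(\xi),\qquad w(\xi)=\rho'(t(\xi)),\qquad e(\xi)=\rho(t(\xi))-\tau w(\xi)^2/2.$$
Then $-w'=d/(1+\tau d)\ge L^{-C}$, where $d=-\rho''(t)$. The inverse of $t\mapsto t-\tau\rho'(t)$ is 1-Lipschitz. So Lemma 8(a) gives
$$X'\delta-\tau w_0\prec n^{-1/2},\qquad t_0-t(\xi)\prec n^{-1/2},\qquad w_0-w(\xi)\prec n^{-1/2}.\tag{7}$$

We claim that
$$\Delta(X)=e(\xi)+\tfrac12w(\xi)^2(X'AX-\tau)+\tfrac16w(\xi)^3\sum_j\rho'''(t_j)(X_j'AX)^3+O_\prec(1/n).\tag{8}$$
Taylor's formula for $F$ gives
$$\Delta=\rho(t_0)-\tfrac12\delta'H\delta+\tfrac16\sum_j\rho'''(t_j)(X_j'\delta)^3+O_\prec(1/n).$$
Since $\sum_j|X_j'\zeta|\prec1$, the cubic term agrees with the one in (8) up to $O_\prec(1/n)$.

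Put $a=X'AX$ and substitute $\delta=w_0AX+\zeta$ in the first two terms. The terms linear in $X'\zeta$ cancel, leaving $\rho(\xi+aw_0)-aw_0^2/2+O_\prec(1/n)$. At $(a,w_0)=(\tau,w(\xi))$ this expression has value $e(\xi)$ and gradient $(w(\xi)^2/2,0)$. Expanding there proves (8).

### 4.4 The first-order condition as a Stein identity

In this subsection $X$ has law $\nu$, so the $n$ rows of the enlarged sample are exchangeable. Define
$$c=-Ew'(X'\lambda)\ge L^{-C},\qquad s=Ew(X'\lambda)^2,\qquad\sigma^2=\tau s/c.$$
These constants do not depend on the law of $x$.

The first-order condition gives $E[w_0X]=E\lambda^+/n$. By (6) and (7),
$$E[Xw(X'\lambda)]\prec n^{-1/2}.\tag{9}$$
Lemma 9 then gives
$$E_X[w_0X]=-c(\lambda-\bar\lambda)+O_\prec(n^{-1/2}),\qquad E_Xw_0^2=s+O_\prec(n^{-1/2}).\tag{10}$$

Let $f(x,\xi)$ be deterministic. Suppose that $f$ and its first three $\xi$-derivatives are bounded by $b(x)(1+|\xi|)^C$, with $b(x)\prec1$. Evaluating at $\xi=x'\lambda$, put
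$$U=E_x[xf],\qquad m=E_xf',\qquad M=E_x[(xx'-I)f'].$$
Then
$$X'U^+=X'U+mX'\delta+w_0\operatorname{tr}(MA)+O_\prec(1/n).\tag{11}$$
To see this, expand $E_x[(x'X)f(x,x'\lambda+x'\delta)]$ in $\delta$.

- The linear term is $mX'\delta+X'M\delta$. By Lemma 8(a) and (Q), $X'M\delta=w_0\operatorname{tr}(MA)+O_\prec(1/n)$.
- In the quadratic term, replacing $\delta$ by $w_0AX$ costs $O_\prec(1/n)$. Lemma 10(a) bounds the result.
- The remainder is $O_\prec(n^{1/2}n^{-3/2})$.

Let $\Theta^+\prec1$ be any symmetric statistic of the enlarged sample. Exchangeability and the first-order condition give
$$E[\Theta^+w_0X'U^+]=n^{-1}E[\Theta^+(\lambda^+)'U^+]\prec1/n.\tag{12}$$

For a test function $\varphi$, define the test function
$$f_\varphi(y)=\int_0^1E\varphi'\big(uy+\sqrt{1-u^2}\,\sigma g\big)\,du.$$
Gaussian integration by parts shows that it solves Stein's equation:
$$yf_\varphi(y)-\sigma^2f_\varphi'(y)=\varphi(y)-E\varphi(\sigma g).\tag{13}$$

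**First use: accuracy $n^{-1/2}$.** Take $\Theta^+=1$. Combine (7) and (10)–(12) with the crude bound $\operatorname{tr}(MA)\prec n^{-1/2}$. After division by $c$,
$$E\big[x'(\lambda-\bar\lambda)f-\sigma^2f'\big]\prec n^{-1/2}.$$
Let $a$ be deterministic with $a(x)\prec1$. Choose $f(x,\xi)=a(x)f_{\varphi(x'\bar\lambda+\cdot)}(\xi-x'\bar\lambda)$. By (13),
$$E[a(x)\varphi(x'\lambda)]=E[a(x)\varphi(x'\bar\lambda+\sigma g)]+O_\prec(n^{-1/2}).\tag{14}$$

If $\bar\lambda\ne0$, apply this with $x\sim\nu$, $\varphi=w$ and $a=x'\bar\lambda/|\bar\lambda|$. The left side is $O_\prec(n^{-1/2})$ by (9). The expectation on the right is at most $-L^{-C}|\bar\lambda|$, because $Ea=0$, $Ea^2=1$ and $w'\le-L^{-C}$. Hence $\bar\lambda\prec n^{-1/2}$.

By Lemma 9, for every law of $x$ in $\mathcal P$,
$$E_x[a(x)\varphi(x'\lambda)]=Ea\cdot E\varphi(\sigma g)+O_\prec(n^{-1/2}).\tag{15}$$
Taking $a=u'x$ for unit vectors $u$ gives $EU_\varphi\prec n^{-1/2}$. Taking $a=(|x|^2-r)/\sqrt r$ gives $\operatorname{tr}M_\varphi\prec1$. Lemmas 9 and 10(c) now give
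$$U_\varphi=E\varphi'(\sigma g)\,\lambda+O_\prec(n^{-1/2}),\qquad\operatorname{tr}(M_\varphi A)\prec1/n.\tag{16}$$

**Second use: accuracy $1/n$.** Let $\langle\cdot\rangle$ denote integration in $x$ against the signed measure $\mu-\gamma$. Let $\Theta=h'(\Phi/\sqrt r-b)$. We claim that for every test function $\varphi$,
$$E[\Theta\,\langle\varphi(x'\lambda)\rangle]\prec1/n.\tag{17}$$

Put $f=f_\varphi$, $U=\langle xf(x'\lambda)\rangle$ and $m=\langle f'(x'\lambda)\rangle$. The leading terms in (15) and (16) are the same for $\mu$ and $\gamma$. Therefore both $U$ and $m$ are $O_\prec(n^{-1/2})$.

Subtract the versions of (11) for $\mu$ and $\gamma$. Using (7) and (16),
$$X'U^+=X'U+m\tau w_0+O_\prec(1/n)\prec n^{-1/2}.$$
By Lemma 8(a), $\Theta^+-\Theta\prec\sqrt{\kappa/r}=n^{-1/2}$. So we may replace $\Theta^+$ by $\Theta$ in (12).

Now integrate over $X$ using (10). Each error of order $n^{-1/2}$, including $\bar\lambda$, is multiplied by $U$ or by $m$. Thus
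$$E[\Theta(-c\lambda'U+\tau sm)]\prec1/n.$$
By (13) and $\langle1\rangle=0$, the expression in parentheses equals $-c\langle\varphi(x'\lambda)\rangle$. This proves (17).

### 4.5 Proof of Proposition 6

Let $\nu=(1-u)\gamma+u\mu$. The $u$-derivative of $Eh(\Phi/\sqrt r-b)$ for $n$ rows equals
$$nE\big\langle h\big((\Phi+\Delta(x))/\sqrt r-b\big)\big\rangle,$$
where $\Phi$ now uses $n-1$ rows. Since $\Delta/\sqrt r\prec n^{-1/2}$, Taylor's formula turns this into
$$\frac n{\sqrt r}E[\Theta\langle\Delta\rangle]+\frac n{2r}E\big[h''(\Phi/\sqrt r-b)\langle\Delta^2\rangle\big]+O_\prec(n^{-1/2}).$$

Each term of (8) contributes $O_\prec(1/n)$ to $E[\Theta\langle\Delta\rangle]$. For the first term this is (17). For the cubic term it is Lemma 10(b). For the second term, write
$$E_x[w^2(x'Ax-\tau)]=\operatorname{tr}(M_{w^2}A)+(\operatorname{tr}A-\tau)E_xw^2,$$
and use (16), Lemma 9 and $\langle w^2\rangle\prec n^{-1/2}$.

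By (8) and (15), $\langle\Delta^2\rangle=\langle e^2\rangle+O_\prec(n^{-1/2})\prec n^{-1/2}$. The derivative is therefore $O_\prec(r^{-1/2}+\sqrt n/r)=O_\prec(n^{-0.1})$, uniformly in $u$ and $b$. Integrate over $u\in[0,1]$. ∎

## 5. Removing the regularization

**Proposition 11.** *Take $n$ rows with law in $\mathcal P$. With probability tending to one, the supremum defining $W$ is attained at some $\hat\lambda$, and $\hat w_j=1/(1+X_j'\hat\lambda)\in[1/L,L]$ for all $j$. Moreover,*
$$W=2\Phi+O_p(1),\qquad|\hat\lambda|/\sigma_\kappa\to_p1,\qquad|\hat w|^2/(ns_\kappa)\to_p1.$$

*Proof.* **Step 1: approximate equations.** In the enlarged sample, $r-\operatorname{tr}A^+=\operatorname{tr}\{A^+(H^+-I)\}$. Exchangeability, Lemma 8(b) and (7) give
$$\kappa=E[d_0\theta X'AX]+O_\prec(n^{-1/2})=\tau c+O_\prec(n^{-1/2}).$$
Write $t=t(\sigma g)$, $w=w(\sigma g)$, $\bar c=-Ew'(\sigma g)$ and $\bar s=Ew^2$. By (15), $c-\bar c$ and $s-\bar s$ are $O_\prec(n^{-1/2})$. Since $E[gw]=-\sigma\bar c$, each of
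$$\tau\bar c-\kappa,\qquad E[tw]=\tau\bar s-\sigma^2\bar c,\qquad\tau^2\bar s-\kappa\sigma^2\tag{18}$$
is $O_\prec(n^{-1/2})$. These errors are $o(\kappa)$ and $o(\tau)$, because $\kappa\ge n^{-0.4}$ and $\tau\ge L^{-C}\kappa$.

**Step 2: $\sigma$ is bounded.** The definition of $\rho$ gives three pointwise inequalities:
$$tw\le1-\tfrac w2\,1_{\{w\ge2\}},\qquad-1-t\le L^{-2}w_+,\qquad t(1-w)\ge\frac{t^2}{1+|t|}.\tag{19}$$
Here $w_+$ is the positive part. The first inequality and (18) give $Ew_+\le5$. The second, together with $t=\sigma g+\tau w$, gives
$$(\tau+L^{-2})w_+\ge(-\sigma g-1)_+.$$
Suppose $\sigma\to\infty$ along a subsequence. First moments then force $\tau\to\infty$. Second moments give $\tau^2\bar s\ge(\frac12-o(1))\sigma^2$. This contradicts (18), since $\kappa_0<1/2$.

**Step 3: $\sigma^2\lesssim\tau\lesssim\kappa$.** By (18), $Et^2=\sigma^2(1-\kappa)+o(1)=O(1)$. So $|t|\le C$ with probability at least $1/2$. On that event, $w$ and $-\rho''(t)$ are bounded below by positive constants. It follows in turn that $\bar s\gtrsim1$, $\tau\lesssim1$, $\bar c\gtrsim1$ and $\tau\lesssim\kappa$.

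Next, $E[gt]=\sigma(1-\tau\bar c)\ge\sigma/2$. By Cauchy–Schwarz and (19),
$$\sigma^2/4\le E[t(1-w)]\,E[g^2(1+|t|)]\lesssim\tau Ew+o(\tau)\lesssim\tau.$$

**Step 4: identifying the parameters.** Whenever $\sigma^2\lesssim\tau\lesssim1$,
$$L^{-3/4}\lesssim1/\omega_{\sigma,\tau}(g)\lesssim L^{1/4}\qquad\text{for }|g|\le L^{1/4}.\tag{20}$$
Indeed, $y=1/\omega$ solves $y-\tau/y=Y$, so $Y\le y\le|Y|+\sqrt\tau$. If $Y<1/2$, then $\sigma\ge L^{-1/4}/2$. In that case $\tau\gtrsim L^{-1/2}$ and $y=\tau/(y-Y)\gtrsim L^{-3/4}$.

Thus, for $|g|\le L^{1/4}$, the regularization is inactive and $w=\omega_{\sigma,\tau}(g)$. The remaining Gaussian tail is negligible in $\bar c$ and $\bar s$.

If $\kappa_0=0$, then (3) gives $\bar c,\bar s\to1$, so $\sigma^2\sim\tau\sim\kappa$. If $\kappa_0>0$, then $\tau$ stays away from zero, since otherwise (3) would give $\tau\bar c\to0$ along a subsequence. By (18) and Lemma 5(a), every limit point of $(\sigma,\tau)$ then solves (1) at $\kappa_0$. In both cases,
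$$\sigma/\sigma_\kappa\to1,\qquad s/s_\kappa\to1.$$

**Step 5: returning to the sample.** Let $\lambda$ now be the regularized maximizer for all $n$ rows, and let $\lambda^{(j)}$ omit row $j$. Equation (15) with $\varphi(\xi)=\xi^2$ gives $|\lambda^{(j)}|^2=\sigma^2+O_\prec(n^{-1/2})$. By Lemma 8, the same holds for $|\lambda|^2$. Lemma 9 and (10) give $n^{-1}\sum w_j^2=s+O_\prec(n^{-1/2})$.

By (Q), $\max_j|X_j'\lambda^{(j)}|\le\sigma L^{1/4}$ with probability tending to one. By (7) and (20), $L^{-3/4}\lesssim1+t_j\lesssim L^{1/4}$ for all $j$, again with probability tending to one.

Let $\hat\lambda$ maximize $\sum_j\rho(X_j'\lambda)$ without the ridge term. On the event of Lemma 7, $|\hat\lambda-\lambda|\le L^C|\lambda|/n$. So each $t_j$ moves by at most $L^Cn^{-1/2}$, and every $1+X_j'\hat\lambda$ lies in $(1/L,L)$.

Hence $\hat\lambda$ is a stationary point of the concave EL objective, and so it maximizes that objective. Finally, $0\le W-2\Phi\le|\hat\lambda|^2$. All the claims follow. ∎

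## 6. The Gaussian case and the proof of Theorem 1

By Propositions 6 and 11, it suffices to treat a standard Gaussian $n\times r$ data matrix $G$. In this section $(\sigma,\tau,s)=(\sigma_\kappa,\tau_\kappa,s_\kappa)$ and $e=-\log\omega-\tau\omega^2/2$.

Choose $\eta_n\to0$ slowly, and define the compact sets
$$\mathcal S=\Big\{w\in[1/L,L]^n:\Big|\frac{|w|}{\sqrt{ns}}-1\Big|\le\eta_n\Big\},\qquad\mathcal T=\Big\{\lambda:\Big|\frac{|\lambda|}\sigma-1\Big|\le\eta_n\Big\}.$$
By Proposition 11, $(\hat w,\hat\lambda)\in\mathcal S\times\mathcal T$ with probability tending to one.

Let $z\in\mathbb R$, $\mathbf g\in\mathbb R^n$ and $\mathbf h\in\mathbb R^r$ be further independent standard Gaussians. Put
$$P_1(w,\lambda)=w'G\lambda+z|w||\lambda|+\sum_i\ell(w_i),$$
$$P_2(w,\lambda)=|\lambda|\,\mathbf g'w+|w|\,\mathbf h'\lambda+\sum_i\ell(w_i).$$
Gordon's comparison theorem holds on compact sets and needs no convexity. It states that $\min_{\mathcal S}\max_{\mathcal T}P_1$ stochastically dominates $\min_{\mathcal S}\max_{\mathcal T}P_2$. Applied to the negatives, it states that $\max_{\mathcal T}\min_{\mathcal S}P_1$ is stochastically dominated by $\max_{\mathcal T}\min_{\mathcal S}P_2$.

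We have $\log(1+t)=\min_{y>0}\{ty+\ell(y)\}$ and $G'\hat w=0$. So $(\hat w,\hat\lambda)$ is a saddle point of $w'G\lambda+\sum\ell(w_i)$, with value $W/2$. Since $\sigma\sqrt{ns}\asymp\sqrt r$, both the min–max and the max–min of $P_1$ equal
$$W/2+z\sigma\sqrt{ns}+o_p(\sqrt r).\tag{21}$$

Let $w_i^\circ=\omega(g_i)$. By (20) and the law of large numbers, $w^\circ\in\mathcal S$ with probability tending to one. Define
$$\Lambda=\sigma(\mathbf g'w^\circ+|\mathbf h||w^\circ|)+\sum_i\ell(w_i^\circ).$$

**Upper bound.** Since $E[g\omega]=-\sqrt{\kappa s}$, we have $\mathbf g'w^\circ+|\mathbf h||w^\circ|=O_p(\sqrt n)$. Choosing $w=w^\circ$ therefore gives
$$\max_{\mathcal T}\min_{\mathcal S}P_2\le\Lambda+o_p(\sqrt r).$$

**Lower bound.** Choose $\lambda=\sigma\mathbf h/|\mathbf h|$. Since $\tau^2s=\kappa\sigma^2$, we can write $\sigma|\mathbf h|=\tau|w^\circ|+b$ with $b=O_p(\sigma)$. By Cauchy–Schwarz, uniformly over $w\in\mathcal S$,
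$$P_2(w,\lambda)\ge\sum_i\big\{(\sigma g_i+\tau w_i^\circ)w_i+\ell(w_i)\big\}+b|w^\circ|-o_p(\sqrt r).$$
The sum is minimized at $w=w^\circ$. Hence
$$\min_{\mathcal S}\max_{\mathcal T}P_2\ge\Lambda-o_p(\sqrt r).$$

**The limit.** Expand $|w^\circ|$ around $\sqrt{ns}$ and $|\mathbf h|$ around $\sqrt r$. By (2), $\sigma g\omega+\ell(\omega)+\tau\omega^2/2=e$. Thus
$$\Lambda=\frac n2\Psi(\kappa)+\sum_i\{e(g_i)-Ee\}+\sigma\sqrt{ns}\,(|\mathbf h|-\sqrt r)+O_p(1).$$
By (3) and Lemma 5, $\|e-Ee\|_4\lesssim\sqrt\kappa$. Also $\operatorname{Var}(e)/\kappa\to\alpha$ and $\sigma^2s/\kappa\to\beta$ for some positive $\alpha,\beta$. Lyapunov's theorem gives
$$\{\Lambda-n\Psi(\kappa)/2\}/\sqrt r\Rightarrow N(0,\alpha+\beta/2).$$

The two comparisons show that (21) has the same limit after the same normalization. Since $z$ is independent of $W$, dividing characteristic functions gives
$$\{W-n\Psi(\kappa)\}/(2\sqrt r)\Rightarrow N(0,\alpha-\beta/2).$$
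Finally, $\alpha-\beta/2=\lim v(\kappa)/(4\kappa)$, which is positive by Lemma 5. This proves Theorem 1. ∎

## 7. Corollaries and examples

*Proof of Corollary 3.* By Lemma 5, $nv(\kappa)\asymp r$, and $nv(\kappa)\sim2r$ when $\kappa\to0$. Moreover,
$$n\Psi(\kappa)-r\asymp r^2/n,\qquad n\Psi(\kappa)-r-r^2/2n\asymp r^3/n^2.$$
Compare these shifts with $\sqrt r$ in Theorem 1. ∎

*Proof of Corollary 4.* The joint law of the blocks is within total variation distance $(J-1)\beta_n(b)$ of the product of their marginals (Yu, 1994). So limit theorems for $J$ i.i.d. block sums carry over. By linear invariance, the block covariance need not approximate the long-run covariance. ∎

The hypotheses hold in the following standard settings.

**Factor models and linear processes.** Suppose $X=\Gamma Z$ with $\Gamma\Gamma'=I$. Suppose $Z$ has finitely or countably many independent standardized entries, with uniformly bounded moments of each order. Then (M) follows from Rosenthal's inequality. Condition (Q) follows from Bai and Silverstein (2010, Lemma B.26), since $\|\Gamma'B\Gamma\|_F=\|B\|_F$. Standardized block sums of linear processes with such innovations have this form. This includes vector autoregressions.

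**Poincaré and log-concave laws.** A Poincaré inequality with constant $C_P$ implies $\|F-EF\|_q\le C_q\sqrt{C_P}\,\||\nabla F|\|_q$. Applying this to $|BX|$ and then to $X'BX$ gives (Q) when $C_P=n^{o(1)}$. It gives (M) when $C_P=O(1)$. All isotropic log-concave laws satisfy (M) by Borell's lemma, and they satisfy (Q) because $C_P\lesssim\log r$ (Klartag, 2023).

**Nonlinear time series.** Let $X_t=H(\epsilon_t,\epsilon_{t-1},\dots)$ with i.i.d. standard Gaussian innovation vectors. Suppose $H$ is $a_k$-Lipschitz in its $k$th argument, with $\sum a_k=O(1)$. By Young's inequality, $m^{-1/2}\sum_{t\le m}X_t$ is an $O(1)$-Lipschitz function of the innovations. If its covariance is bounded below, the standardized block sum has $C_P=O(1)$.

**Instruments times residuals.** Let $X=\epsilon Z$, where $Z$ is isotropic and satisfies (M), $E[\epsilon\mid Z]=0$, $E[\epsilon^2\mid Z]\ge c$ and $E[\epsilon^6\mid Z]\le C$. Then (M) holds after standardization, and Theorem 2 applies. The common random scale usually violates (Q), so Theorem 1 makes no claim for this example.
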